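# Cantor spectrum for the magnetic Bloch electron at every irrational flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for a generic analytic periodic potential, the two-dimensional Schrödinger operator with a constant magnetic field has Cantor spectrum for every irrational flux and every nonzero coupling. For a generic potential with square or hexagonal symmetry, the spectrum also has Lebesgue measure zero. No tight-binding, semiclassical or arithmetic assumption is made. The same results hold for the Peierls substitution of a generic analytic band function.

## 1. The problem and the results

Let $\Gamma\subset\mathbb R^2$ be a lattice, with dual $\Gamma^*=\{n:n\cdot\Gamma\subset2\pi\mathbb Z\}$. For a real $\Gamma$-periodic potential $V$, consider on $L^2(\mathbb R^2)$
$$H(B,V)=\Pi_1^2+\Pi_2^2+V,\qquad \Pi=-i\nabla-\tfrac B2(-x_2,x_1).$$
The flux is $B\,|\mathbb R^2/\Gamma|/2\pi$. A *Cantor set* means a nonempty closed set with no interior and no isolated points.

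Since Azbel [Az] and Hofstadter [Ho], the spectrum has been expected to be a Cantor set at irrational flux. Lein's thesis [Le, §4.1] states this as a fact, citing Gruber [G1]. That paper only approximates $H$ by operators with Cantor spectrum from an ambient $C^*$-algebra. Gruber [G2] points out that the statement for $H$ itself is unknown.

The statement cannot hold for all $V$. Constant potentials give Landau levels, and potentials depending on one coordinate give bands. Some nonconstant potentials also retain a Landau level as an eigenvalue [Da].

### Previous results

For the continuum operator, Helffer and Sjöstrand [HS] obtained Cantor structure in parts of the spectrum. They require symmetric potentials, an asymptotic regime, and special fluxes with large partial quotients. Dinaburg, Sinai and Soshnikov [DSS] obtained spectrum of positive measure for weak, nearly one-dimensional potentials at Diophantine flux.

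Results for all irrational frequencies concern discrete models, or models reducible to them.

- The almost Mathieu operator has Cantor spectrum [AJ]. At critical coupling the spectrum has measure zero [La, AK].
- Zero measure is also known for a quantum graph model of graphene [BHJ] and for self-dual extended Harper operators (see [BJK]).
- Discrete one-frequency Schrödinger operators have Cantor spectrum for $C^0$-generic potentials [ABD].
- Ge, Jitomirskaya and You recently proved Cantor spectrum for analytic Type I operators [GJY1] and in the supercritical regime [GJY2].

Even a single Landau band of $H(B,V)$ has infinite range in both lattice directions, so these results do not apply to it.

### New results

Let $G\subset O(2)$ be a group preserving $\Gamma$. Assume that either $G\subset\{\pm1\}$, or $G$ contains a rotation of order at least $3$. This includes the trivial group and the full symmetry groups of the square and hexagonal lattices.

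Fix $\rho>0$. Let $\mathcal X$ be the Banach space of real $G$-invariant potentials
$$V=\sum_{n\in\Gamma^*}V_ne^{in\cdot x},\qquad \|V\|=\sum|V_n|e^{\rho|n|}<\infty .$$
A Borel set is *shy* if some compactly supported probability measure vanishes on all its translates. Countable unions of shy sets are shy [HSY].

**Theorem 1.** There is a meagre and shy set $\mathcal N\subset\mathcal X$ such that the following holds for every $V\notin\mathcal N$, every real $\lambda\ne0$ and every $B$ with irrational flux.

(a) The spectrum of $H(B,\lambda V)$ is a Cantor set.

(b) If $G$ contains a rotation of order at least $3$, the spectrum has Lebesgue measure zero.

For each fixed irrational flux, (a) and (b) with $\lambda=1$ also hold on a dense $G_\delta$ in the space of $G$-invariant periodic $C^k$ potentials, $0\le k\le\infty$.

**Theorem 2.** The same statements hold for the Harper-type operators $\lambda\sum V_nU_n$, where the $U_n$ are the magnetic translations (2.1).

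In view of [DSS], (b) cannot be expected without symmetry. The theorems do not decide the question for an individual potential such as $\cos x_1+\cos x_2$, and they do not assert that every labelled gap is open.

### Method

We attach to each energy a lattice polygon, which is a point exactly when the energy lies in a gap (§§2–4). This extends to infinite range the quantization of acceleration in [Av1, AJS]. Selecting good complex phases is an idea of [AJS].

Failure of (a) or (b) forces an identity between Green functions (§4). The main two identities are versions of Kotani's reflectionless property [Ko], which we derive variationally. Averaging Lyapunov exponents to gain smoothness goes back to [Av2].

We then show that these identities have infinite codimension in $V$ (§§6–7). The solution bundle in §7 is akin to the intrinsic center used in [GJY1, GJY2].

## 2. Reduction to a matrix over the rotation algebra

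Complex conjugation reverses $B$, so assume $B>0$. Put $r=B^{-1}(-\Pi_2,\Pi_1)$. Then $L^2(\mathbb R^2)=\mathcal H\otimes\mathcal H'$, where $\Pi$ acts irreducibly on $\mathcal H$ and $x-r$ acts on $\mathcal H'$. The oscillator $H_0=\Pi_1^2+\Pi_2^2$ has simple eigenvalues $(2k+1)B$ on $\mathcal H$. For $n,p\in\Gamma^*$,
$$U_n=e^{in\cdot(x-r)},\qquad U_nU_p=e^{in\wedge p/2B}U_{n+p},\qquad e_n:=e^{in\cdot x}=e^{in\cdot r}U_n.\tag{2.1}$$

Let $\mathcal A_h$ be the Banach algebra of series $a=\sum a_nU_n$, with $a_n$ bounded on $\mathcal H$ and $\|a\|_h=\sum\|a_n\|e^{h|n|}<\infty$. For a formal series and $\eta\in\mathbb C^2$, put $a^\eta=\sum e^{\eta\cdot n}a_nU_n$. Imaginary $\eta$ act by unitary conjugations. In particular,
$$U_{-n}aU_n=a^{iy(n)},\qquad y(n)\cdot p=p\wedge n/B.\tag{2.2}$$
At irrational flux, the points $y(n)$ are dense modulo $\Gamma$ as $n\to\infty$ in any open cone.

**Symmetry.** A rotation $O\in G$ acts on operators by conjugation with $\psi\mapsto\psi\circ O^{-1}$. A reflection acts by $T\mapsto\Theta T^*\Theta^{-1}$, where $\Theta\psi=\bar\psi\circ O^{-1}$. Call these maps $\iota_O$. They are complex linear automorphisms and anti-automorphisms, respectively. They fix $H_0$ and $V$, and send $U_n,e_n$ to $U_{On},e_{On}$. Put $S=|G|^{-1}\sum_O\iota_O$.

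**Feshbach reduction.** Let $D$ be a disc about $0$ of integer radius. Choose $d$ with
$$(2d+1)B>\sup_D|z|+2\|V\|+1.\tag{2.3}$$
Let $P$ project onto the first $d$ oscillator levels. Then $\mathcal M_h=P\mathcal A_hP$ consists of series with $d\times d$ matrix coefficients. It carries the faithful trace $\tau(a)=\operatorname{tr}a_0$.

For $z\in D$, put $R_0=(1-P)(H_0-z)^{-1}$ and
$$R=R_0(1+VR_0)^{-1},\qquad K=(1-RV)P,\qquad K^\sharp=P(1-VR),$$
$$a(z)=P(H-z)P-PVRVP .$$
These belong to $\mathcal A_\rho$ by a Neumann series. The usual Schur complement identities are
$$(H-z)K=K^\sharp(H-z)=a,\qquad R(H-z)=1-K,\qquad PK=K^\sharp P=P,\tag{2.4}$$
$$a(\bar z)=a(z)^*,\qquad \operatorname{Im}a(z)=-(\operatorname{Im}z)K^*K,\qquad K^*K\ge P.\tag{2.5}$$
Moreover, $H-z$ is invertible if and only if $a(z)$ is, and then $a(z)^{-1}=P(H-z)^{-1}P$.

Write $[T]=K^\sharp TK$. Then $S[T]=[ST]$, and replacing $V$ by $V+tW$ changes $a$ into
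$$a+t[W]-t^2[WRW]+O(t^3).\tag{2.6}$$

**Choice of $h$.** Let $\beta_y$ be conjugation by $e^{iy\cdot\Pi}$. It multiplies $e_n$ by $e^{in\cdot y}$, and adds to $H_0$ an operator of degree one in $\Pi$. Also, $e^{iy\cdot\Pi}P$ is entire in $y$.

For large $C$ we have $R_0=(1-P)(H_0+CP-z)^{-1}$. Hence $\beta_yR_0$ is holomorphic near $y=0$, uniformly in $z\in D$. By the Neumann series, we can fix $0<h<\rho/8$ such that
$$\beta_yR,\qquad e^{iy\cdot\Pi}K,\qquad K^\sharp e^{-iy\cdot\Pi}\tag{2.7}$$
are bounded and holomorphic, with values in $\mathcal A_h$, for $z\in D$ and complex $|y|<4h$.

Let $\mathcal B$ be the algebra of bounded holomorphic maps $D\to\mathcal M_h$. Let $\mathcal T\subset\mathcal B$ consist of the finite sums of terms $z^kfU_n$, with $f$ a matrix.

## 3. A piecewise affine function that detects invertibility

In this section the flux is irrational. For $a\in\mathcal M_h$ and real $|\eta|<h$, define
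$$F_a(\eta)=\tau\log|a^\eta|.$$
This logarithm of the Fuglede–Kadison determinant is an analogue of the Ronkin function of an amoeba.

It is the decreasing limit of the continuous functions $F_{a,\epsilon}=\frac12\tau\log(|a^\eta|^2+\epsilon)$, so it is upper semicontinuous in $(a,\eta)$. By Brown's theorem [Br], it is subharmonic along holomorphic families. It is unchanged by imaginary shifts of $\eta$. Thus $F_a$ is either identically $-\infty$, or finite and convex.

If $a^\eta$ is invertible, then $(a^\zeta)^{-1}$ is holomorphic for $\zeta$ near $\eta+i\mathbb R^2$. It therefore equals $g^\zeta$ for a formal series $g$ that converges absolutely there. We call $g$ the *formal inverse at $\eta$*. It is locally constant in $\eta$. With $\tau(gb)=\sum\operatorname{tr}g_nb_{-n}$, we have
$$\partial_tF_{a+tb}(\eta)|_{t=0}=\operatorname{Re}\tau(gb),\qquad \nabla F_a(\eta)=\operatorname{Re}\sum_n n\operatorname{tr}(g_{-n}a_n).\tag{3.1}$$

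**Theorem 3.** Suppose that $F=F_a$ is finite. Locally, $F$ is the maximum of finitely many affine functions with gradients in $\Gamma^*$. The element $a^\eta$ is invertible if and only if $F$ is affine near $\eta$.

*Proof.* Choose a basis $n_1,n_2$ of $\Gamma^*$, and use coordinates $(s,t)=(\eta\cdot n_1,\eta\cdot n_2)$. On $\ell^2(\mathbb Z;\mathbb C^d)$, represent $U_{n_1}$ by the shift and $U_{n_2}$ by multiplication by $e^{i(\theta+j\alpha)}$. Here $\alpha/2\pi$ is irrational.

Write $a(\theta)$ for the image of $a$. The image of $a^\eta$ is $e^{sj}a(\theta-it)e^{-sj}$. The trace $\tau$ is the $\theta$-average of the trace of any diagonal block.

*Step 1: volumes.* Consider weights $\phi:\mathbb Z\to\mathbb R$ whose increments $\phi'(j)=\phi(j+1)-\phi(j)$ change value at most three times. Keep $(\phi'(j),t)$ in a compact subset of the disc $|\eta|<h$.

Let $T_\phi$ be the restriction of $e^\phi a(\theta-it)e^{-\phi}$ to vectors supported in $[1,N]$. Put $\operatorname{Vol}(\phi)=\det(T_\phi^*T_\phi)^{1/2}$. Uniformly in $\phi,\theta,t$,
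$$\log\operatorname{Vol}(\phi)\le\sum_{j=1}^NF(\phi'(j),t)+o(N).\tag{3.2}$$
The same bound holds for the product of all singular values except the smallest.

To see this, approximate $\log(x+\epsilon)$ by polynomials. The matrices decay exponentially off the diagonal, so the ends of the box and the changes of slope contribute $o(N)$ to the trace of each power of $T_\phi^*T_\phi$. Unique ergodicity then gives
$$\tfrac12\log\det(T_\phi^*T_\phi+\epsilon)=\sum_{j=1}^N F_{a,\epsilon}(\phi'(j),t)+o(N).$$
By Dini's theorem, $F_{a,\epsilon}\to F$ locally uniformly. Both bounds follow.

For a linear weight, $T_\phi^*T_\phi$ is a compression of $|a^\eta|^2$. Jensen's inequality in its eigenbasis gives
$$\int_0^{2\pi}\log\operatorname{Vol}(sj)\,\frac{d\theta}{2\pi}\ge NF(s,t).\tag{3.3}$$

Finally, the Cauchy–Binet formula and summation by parts give
$$\operatorname{Vol}(\phi)^2=\sum_Y|\det a_Y|^2\exp\Big(2\sum_jq_Y(j)\phi'(j)\Big).\tag{3.4}$$
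Here $Y$ runs over sets of $dN$ rows, and $a_Y$ is the submatrix of $a(\theta-it)$ with these rows and the columns of the box. The integer $q_Y(j)$ is the number of rows of $Y$ to the right of $j$, minus the number of columns of the box to the right of $j$. Each site has only $d$ rows, so $q_Y$ is nondecreasing on $[1,N]$.

*Step 2: integer slopes.* Suppose that $p=\partial_sF(s,t)$ exists and $c=\operatorname{dist}(p,\mathbb Z)>0$. For $0\le k\le N$, let $\phi_k'$ equal $s-\delta$ on $[1,k]$, $s+\delta$ on $(k,N]$, and $s$ elsewhere.

By monotonicity of $q_Y$, each $Y$ admits a $k$ with
$$\sum_j(q_Y(j)-p)(\phi_k'(j)-s)\ge c\delta N .$$
Hence (3.4) gives
$$\operatorname{Vol}(sj)^2\le e^{-2c\delta N}\sum_{k=0}^N\operatorname{Vol}(\phi_k)^2e^{-2p\sum_j(\phi_k'(j)-s)}.$$
By (3.2), $\log\operatorname{Vol}(sj)\le N(F(s,t)-c\delta+o(\delta))+o(N)$. For small $\delta$, this contradicts (3.3).

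The same argument applies with $n_1,n_2$ exchanged. So every gradient of $F$ lies in $\Gamma^*$. Since $F$ is convex and locally Lipschitz, the first assertion follows. Near an invertible point $F$ is smooth, and hence affine.

*Step 3: good heights.* Conversely, suppose that $F$ is affine on a square of half-side $\delta$ about $(s_0,t_0)$. The functions
$$v_N=N^{-1}\log\operatorname{Vol}(s_0j)-F(s_0,t)$$
are subharmonic in $w=e^{i\theta+t}$ on an annulus. They are at most $o(1)$ and have nonnegative circular means. So they tend to $0$ in $L^1$.

On a smaller annulus, the Riesz decomposition gives $v_N=\int\log|w-\zeta|\,d\omega_N(\zeta)+o(1)$ uniformly, where the mass of $\omega_N$ tends to $0$. Therefore
$$\min_\theta v_N\ge\int\log\big|e^t-|\zeta|\big|\,d\omega_N(\zeta)-o(1).$$
The right side tends to $0$ in $L^1(dt)$. So for almost every $t$ near $t_0$, we have $v_N\ge-o(1)$ uniformly in $\theta$ along a subsequence.

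*Step 4: invertibility.* Fix such a $t$. Put $k=\lfloor N/2\rfloor$ and $\phi_\pm=s_0j\pm\delta|j-k|$. By (3.4) and Cauchy–Schwarz,
$$\operatorname{Vol}(\phi_+)\operatorname{Vol}(\phi_-)\ge\operatorname{Vol}(s_0j)^2.$$
Since $F$ is affine, (3.2) is then an equality up to $o(N)$ for $\phi_-$. The smallest singular value of $T_{\phi_-}$ is thus at least $e^{-o(N)}$.

Let $A$ represent $a^{(s_0,t)}$, and put $w_k(j)=e^{-\delta|j-k|}$. Split a finitely supported $\psi$ into its parts inside and outside the box. This gives
$$|\psi(k)|\le e^{o(N)}\big(\|w_kA\psi\|+Ce^{-\delta N/5}\|w_k^{1/2}\psi\|\big).$$
The estimate holds for all $\theta$, so by covariance it holds for all $k$.

Multiply by $e^{s'k}$, where $|s'|\le\delta/4$, and sum the squares. For large $N$ the last term is absorbed. Thus $a^{(s_0+s',t)}$ is bounded below. It is invertible because the algebra has a faithful finite trace.

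Exchanging the coordinates, we obtain invertibility on the boundary of a small rectangle about $(s_0,t_0)$. The formal inverse is constant along this boundary. By convexity of the exponential, it converges absolutely inside the rectangle, and it is an inverse there too. ∎

If $a'\to a$ in $\mathcal M_h$, then $F_{a'}\to F_a$ on the dense set of invertible points. By convexity, the convergence is locally uniform. Since gradients lie in a lattice, we obtain for each compact set $C$
$$\partial F_{a'}(C)\subset\operatorname{conv}\partial F_a(C)\qquad\text{for $a'$ near $a$},\tag{3.5}$$
where $\partial$ denotes the subdifferential. At invertible points, the gradient is locally constant in $a$.

## 4. Three obstructions

Fix $V$ and an irrational flux. Write $F_z=F_{a(z)}$, and $g_0(z)=a(z)^{-1}$ off the spectrum.

The subharmonic function $F_z(0)$ is finite at almost every real $E\in D$. For such $E$, the function $F_E$ is even and $G$-invariant. Near $0$,
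$$F_E(\eta)=F_E(0)+\max_{m\in\Delta(E)}m\cdot\eta,$$
where $\Delta(E)$ is a lattice polygon invariant under $G$ and $-1$. By Theorem 3, $E$ lies in the spectrum exactly when $\Delta(E)\ne\{0\}$.

In that case, for each vertex $m$, choose $\eta_m\in\mathbb Q\Gamma^*$ in the interior of the convex *cell* $\{F_E=F_E(0)+m\cdot\eta\}$. Take $\eta_{-m}=-\eta_m$. If $\Delta(E)$ is a segment, take $\eta_m\in\mathbb Qm$.

On a disc $D'\ni E$ with rational real centre and rational radius, $a(z)^{\eta_m}$ is invertible and $\nabla F_z(\eta_m)=m$. Denote the formal inverse by $g_m(z)$. Then $g_{-m}(\bar z)=g_m(z)^*$. By convexity,
$$u_m(z):=F_z(0)-F_z(\eta_m)+m\cdot\eta_m\ge0,\qquad u_m(E)=0.\tag{4.1}$$
The inequality persists when $a$ is replaced by $a+tb$ with $t$ small. We then write $u_{m,t}$.

**Lemma 4.** If (a) or (b) fails for $H(B,V)$, then for some $D$ one of the following holds.

- **(A)** On an interval $I$, $\Delta(E)=[-m,m]\ne\{0\}$ and $u_m=0$.
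- **(B)** $\Delta(E)$ is two-dimensional on a set of positive outer measure.
- **(C)** The spectrum has an isolated point.

*Proof.* Suppose that the spectrum contains an interval. Choose $E$ in it with $F_E$ finite and with the fewest lattice points in $\Delta(E)$. By (3.5), $\Delta(E')=\Delta(E)$ for $E'$ near $E$. Then $m$ is a subgradient of $F_{E'}$ at both $0$ and $\eta_m$, so $u_m(E')=0$. This gives (A) or (B).

If $G$ contains a rotation of order at least $3$, then $\Delta(E)$ is never a segment. So positive measure gives (B). ∎

**Lemma 5.** In case (A), for every $b\in\mathcal B$, we have as distributions on $I$
$$\tau(g_0b)(E+i0)+\tau(g_0b)(E-i0)=\tau\big((g_m+g_{-m})b\big)(E).\tag{4.2}$$

*Proof.* By linearity, assume $b(\bar z)=b(z)^*$. For small real $t$, (2.5) gives $\|(a+tb)^{-1}\|\le2/\operatorname{Im}z$ above $I$.

Take $0\le\varphi\in C_c^\infty(I)$, with an almost analytic extension $\tilde\varphi$. For holomorphic $f$, Stokes' formula gives
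$$\int\varphi(E)f(E\pm i\delta)\,dE=\pm2i\int_{\pm\operatorname{Im}z>0}f(z\pm i\delta)\,\bar\partial\tilde\varphi\,d^2z.\tag{4.3}$$
Put $L_\delta(t)=\int\varphi(E)u_{m,t}(E+i\delta)\,dE\ge0$. The function $\partial_t^2u_{m,t}$ is the real part of a holomorphic function of size $O((\operatorname{Im}z)^{-2})$. So by (4.3), $L_\delta''$ is bounded uniformly in $\delta$ and $t$.

Upper semicontinuity gives $L_\delta(0)\to0$ as $\delta\to0$. Nonnegativity then forces $L_\delta'(0)\to0$. By (3.1), this is (4.2). ∎

In case (B), there are only countably many choices of $(\Delta,(\eta_m),D')$. Fix one that is shared by a set $\mathcal E$ of energies of positive outer measure.

**Lemma 6.** In case (B), the series $g_m(z)+g_{-m}(z)$ is independent of the vertex $m$, for all $z\in D'$.

*Proof.* By (2.5), $\operatorname{Im}g_0\ge(\operatorname{Im}z)g_0^*g_0$ in the upper half-disc, and $a'\le0$ on the real axis. Since $\|g_0\|\le1/\operatorname{Im}z$, both $\tau(g_0)$ and $-\tau(g_0a')$ have imaginary part bounded below. So they have finite vertical limits almost everywhere.

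Take $E\in\mathcal E$ where these limits exist. By (3.1), (4.1) and upper semicontinuity,
$$\tau(g_0^*g_0)(E+i\delta)=O(1/\delta),\qquad u_m(E+i\delta)=c_m\delta+o(\delta).$$

Let $b=b^*\in\mathcal T$ be independent of $z$. Put $t=s\delta$, with $|s|\,\|b\|\le1/2$. For vertices $m,m'$, the function $w=u_{m,t}+u_{m',-t}$ is nonnegative and harmonic on a fixed upper half-disc about $E$.

At $z=E+ik\delta$ with $k=1,2$, the resolvent identity gives
$$F_{a+tb}(0)+F_{a-tb}(0)-2F_a(0)=O\big(t^2\tau(g_0^*g_0)\big)=O(s^2\delta).$$
With $\kappa=\operatorname{Re}\tau((g_m-g_{m'})(E)b)$, we obtain
$$w(E+ik\delta)=\delta\big(k(c_m+c_{m'})-s\kappa+O(s^2)+o(1)\big).$$

Harnack's inequality on a disc tangent to $\mathbb R$ at $E$ gives $w(E+2i\delta)\le(2+O(\delta))\,w(E+i\delta)$. Hence $s\kappa\le Cs^2$ for both signs of $s$, and so $\kappa=0$.

Since $2\operatorname{Re}\tau(g_mb)=\tau((g_m+g_{-m})b)$ on the real axis, the claim holds at uncountably many $E$. It extends to $D'$ by analyticity. ∎

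### A common form

Define a complex measure $\nu$ on pairs $(z,\eta)$ in each case.

- **(A)** Fix a nonzero $\varphi\ge0$. Let $\nu$ represent, through (4.3), the pairing of $\varphi$ with the left side minus the right side of (4.2).
- **(B)** Fix an edge $[m,m']$ of $\Delta$. Let $\nu$ be Lebesgue measure on an interval in $D'$, times $\delta_{\eta_m}+\delta_{-\eta_m}-\delta_{\eta_{m'}}-\delta_{-\eta_{m'}}$.
- **(C)** Let $\nu$ be $(z-\mu)\,dz$ on a small circle about the isolated point $\mu$, times $\delta_0$.

Write $g=g(z,\eta)$ for the formal inverse, and put
$$\Lambda(b)=\int\tau(gb)\,d\nu,\qquad \Omega(c,b)=\int\tau(gcgb)\,d\nu.$$
Every power of $\|g^\eta\|$ is $|\nu|$-integrable.

In all three cases, $\Lambda=0$ on $\mathcal B$. In case (C), this holds because $g_0$ has a simple pole. By cyclicity of $\tau$, it follows that
$$\Omega(ac,b)=\Omega(ca,b)=0\qquad(b,c\in\mathcal B).\tag{4.4}$$

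Choose all intervals and circles rational, and fix one pair $\varphi,\tilde\varphi$ for each interval and each $D$. Apart from the real parameter $\mu$, there are then only countably many triples $(D,d,\nu)$.

For each triple and each $b\in\mathcal T$, regard $\Lambda(b)$ as a function of $(B,\mu,V)$. Its domain is the set where (2.3) holds and the required inverses exist. Rational fluxes are allowed here.

**Lemma 7.** This domain is open. On it, $\Lambda(b)$ is smooth in $V$. Both $\Lambda(b)$ and its $V$-derivatives are locally Lipschitz in $(B,\mu,V)$.

*Proof.* Identify the spaces $\mathcal H$ by scaling, so that $P$ is fixed. Since $rR_0$ and $rP$ are bounded, the $B$-derivatives of $e^{in\cdot r}R_0$ and $e^{in\cdot r}P$ are $O(1+|n|)$. The phase in (2.1) has $B$-derivative $O(|n||p|)$. By the resolvent identity, $a$ and its $V$-derivatives are therefore locally Lipschitz in $B$, in the norm $\|\cdot\|_{\rho/2}$.

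Differentiating $(a^{\eta+iy})^{-1}$ four times in $y$ gives
$$\sum(1+|n|)\|(g^\eta)_n\|\le C(1+\|g^\eta\|)^5.$$
So $g^\eta$ remains an approximate inverse in $\ell^1$ when $B$ varies. This proves openness. It also shows that each integrand, and each of its $V$-derivatives, has a Lipschitz constant polynomial in $\|g^\eta\|$.

In case (A), the bound $\|g_0\|\le1/|\operatorname{Im}z|$ holds for all parameters. All other inverses are locally bounded. So these constants are integrable. ∎

The main step is the following transversality statement. Its proof occupies §§6–7.

**Proposition 8.** At a point of irrational flux where (A), (B) or (C) holds, the following two statements cannot both be true.

1. The space $\mathcal T_0=\{b\in\mathcal T:\partial_W\Lambda(b)=0\text{ for all }W\in\mathcal X\}$ has finite codimension in $\mathcal T$.
2. There is a subspace $\mathcal X_0\subset\mathcal X$ of finite codimension such that $\partial_W^2\Lambda(b)=0$ for all $W\in\mathcal X_0$ and $b\in\mathcal T_0$.

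## 5. Proof of Theorem 1 from Proposition 8

Fix a triple $(D,d,\nu)$, a real basis $(b_i)$ of $\mathcal T$, and a dense sequence $(W_j)$ in $\mathcal X$. Let $\mathcal I$ be the countable family consisting of the functions $\operatorname{Re}\Lambda(b_i)$ and all minors of the matrix $(\partial_{W_j}\operatorname{Re}\Lambda(b_i))$.

Consider a point as in Proposition 8. We claim that the members of $\mathcal I$ vanishing there have $V$-differentials spanning an infinite-dimensional space.

Suppose not. Then the common kernel $\mathcal X_0$ of these differentials has finite codimension, and so does $\mathcal T_0$. The matrix has some finite rank $k$ at the point. Its minors of size $k+1$ vanish there, so their derivatives along $\mathcal X_0$ vanish too. By multilinearity and continuity, this remains true for minors formed from arbitrary elements of $\mathcal T$ and $\mathcal X$.

Border a nonzero $k$-minor by a row $b\in\mathcal T_0$ and a column $W\in\mathcal X_0$. The new row and column both vanish at the point. The derivative of the determinant along $W$ is therefore the $k$-minor times $\partial_W^2\operatorname{Re}\Lambda(b)$. Applying this to $b$ and $ib$ gives statement 2, which contradicts Proposition 8.

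Now suppose that (a) or (b) fails for $H(B,\lambda V)$. Put $q=(B,\mu,\lambda)\in\mathbb R^3$. By the claim, $(q,V)$ is a zero of one of countably many locally Lipschitz maps $f$ into $\mathbb R^4$, and $D_Vf$ is onto there.

Choose a four-dimensional subspace $Y\subset\mathcal X$ on which $D_Vf$ is bijective. On a small compact box times a small closed ball,
$$|f(q,V')-f(q,V'')|\ge c\|V'-V''\|\qquad\text{whenever }V'-V''\in Y.$$
The projection to $\mathcal X$ of the zero set in this neighbourhood is closed. It meets each translate of $Y$ in a Lipschitz image of a subset of $\mathbb R^3$, which is a null set. So the projection is nowhere dense and shy. By separability, countably many such neighbourhoods suffice. Their projections make up $\mathcal N$.

For the $C^k$ statement, fix $B$. The spectrum is continuous in Hausdorff distance under bounded perturbations of $V$. Thus each of the following conditions is open:

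- the spectrum does not contain a given rational interval;
- it has measure less than $1/N$ in $[-N,N]$;
- it meets a given open interval in at least one point;
- it meets a given open interval in at least two points.

Hence (a) and (b) define $G_\delta$ sets. These contain $\mathcal X\setminus\mathcal N$, which is dense. ∎

## 6. Potentials generate all perturbations

Assume that both statements in Proposition 8 hold. Call $c\in\mathcal B$ *null* if $\Omega(Sc,b)=0$ for all $b\in\mathcal T_0$. Call an operator $T$ null if $[T]$ is null. The null elements form a closed subspace of $\mathcal B$.

**Lemma 9.** We have $z\mathcal T_0\subset\mathcal T_0$, and every element of $\mathcal T$ is null.

*Proof.* Let $\mathcal D_k$ consist of the finite sums of operators $z^jw(x)\Pi^\beta$ with $|\beta|\le k$. Here $w$ is periodic, with $\|w\|_{\rho'}<\infty$ for all $\rho'<\rho$. Put $\mathcal D=\bigcup\mathcal D_k$. By (2.7), $[T]\in\mathcal B$ for $T\in\mathcal D$. By continuity, it suffices to treat trigonometric polynomials $w$.

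By (2.6), $\partial_W\Lambda(b)=-\Omega([W],b)$, so every function $w$ is null. By (2.4) and (4.4), $T(H-z)$ and $(H-z)T$ are null for all $T\in\mathcal D$.

*Step 1: rapidly oscillating potentials.* By (2.6),
$$\partial_W^2\Lambda(b)=2\Omega([WRW],b)+O(\|[W]\|_{\mathcal B}^2).\tag{6.1}$$
For fixed trigonometric polynomials $w,w'$, and for $Z=1$ or $Z=R$,
$$\|[we_pZe_{p'}w']\|_h\le Ce^{-2h|p+p'|}.\tag{6.2}$$
Indeed, conjugation by $e_p$ is isometric on $\mathcal A_h$, and $\|e_{p+p'}\|_h=e^{h|p+p'|}$. Insert $e^{-iy\cdot\Pi}e^{iy\cdot\Pi}$ between the factors. Then use (2.7) to continue to $y=3ih(p+p')/|p+p'|$, which gains a factor $e^{-3h|p+p'|}$.

Next, $e_p^*(H-z)e_p=|p|^2+Y$, where $Y=H-z+2p\cdot\Pi$. Put $\Sigma=\sum_{k=0}^4(-Y)^k|p|^{-2k-2}$. By (2.4),
$$e_p^*Re_p\,wK=\Sigma wK-e_p^*Ke_p\Sigma wK-e_p^*Re_p(Y/|p|^2)^5wK.$$
Multiply on the left by $K^\sharp w$. The middle term becomes exponentially small by (6.2), and the last term is $O(|p|^{-5})$. Add the results for $p$ and $-p$. With $\omega=p/|p|$,
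$$[w(e_p^*Re_p+e_pRe_p^*)w]=\frac{2[w^2]}{|p|^2}+\frac{8[w(\omega\cdot\Pi)^2w]-2[w(H-z)w]}{|p|^4}+O(|p|^{-5}).\tag{6.3}$$
Both $w^2$ and $w(H-z)w=\frac12\{w^2,H-z\}+|\nabla w|^2$ are null. Braces denote anticommutators.

Take $w$ real, and even if $-1\in G$. Take $\xi\in\Gamma^*\setminus\{0\}$ such that $O\xi\ne\pm\xi$ for every $O\in G\setminus\{\pm1\}$. For each $N$, choose a real unit vector $(c_j)$, with $1\le j\le\operatorname{codim}\mathcal X_0+1$, such that
$$W=\sum_jc_j\,S\big(w\cos(jN\xi\cdot x)\big)\in\mathcal X_0.$$

By (6.2), $[W]$ is exponentially small in $N$. So are the terms of $[WRW]$ whose large frequencies do not cancel. The remaining terms form a fixed positive multiple of $\sum_jc_j^2\,S(\cdot)$, applied to (6.3) with $p=jN\xi$.

Insert this in (6.1), multiply by $N^4$, and let $N\to\infty$. Since $\sum c_j^2j^{-4}$ is bounded below, $w(\xi\cdot\Pi)^2w$ is null.

Comparing $1$, $w$ and $1+w$ shows that $\{w,(\xi\cdot\Pi)^2\}$ is null. If $-1\in G$ and $w$ is odd, this operator is killed by $S$, so it is null as well. Varying $\xi$, we conclude that
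$$\{w,\Pi_\pm^2\}\quad\text{and}\quad\{w,H_0\}\quad\text{are null for all }w,\qquad\Pi_\pm=\Pi_1\pm i\Pi_2.\tag{6.4}$$

Since $\{w,H_0\}=\{w,H-z\}+2w(z-V)$, the operator $zw$ is null. This says that $z\mathcal T_0\subset\mathcal T_0$. Hence null elements remain null after multiplication by $z$.

*Step 2: all differential operators.* Put $\partial_\pm w=[\Pi_\pm,w]$. We have $H_0=\Pi_-\Pi_++B$ and $[H_0,\Pi_+]=-2B\Pi_+$. Modulo $\mathcal D_k+\mathcal D(H-z)$, the space $\mathcal D_{k+1}$ is spanned over $\mathbb C[z]$ by the operators $w\Pi_\pm^{k+1}$.

The commutator of $H$ with $w\Pi_+^k$ is null. Expanding it shows that, for $k\ge1$,
$$(\partial_-w)\Pi_+^{k+1}+(\partial_-\partial_+w-2kBw)\Pi_+^k\quad\text{is null modulo }\mathcal D_{k-1}.\tag{6.5}$$
By (6.4), applied to $\partial_-w$, the operator $(\partial_-w)\Pi_+^2+(\partial_-\partial_+w)\Pi_+$ is null. Subtract (6.5) with $k=1$. Since $B\ne0$, it follows that $w\Pi_+$ is null. The same argument applies to $\Pi_-$, so $\mathcal D_1$ is null.

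Suppose that $\mathcal D_k$ is null, with $k\ge1$. Then (6.5) shows that $v\Pi_+^{k+1}$ is null whenever $v$ has mean zero. Applying (6.5) with index $k+1$ and $w=1$ shows that $\Pi_+^{k+1}$ is null. The same holds for $\Pi_-$. By induction, all of $\mathcal D$ is null.

*Step 3: all matrices.* By (2.7), the map $y\mapsto[e_ne^{iy\cdot\Pi}]$ is real analytic on $\mathbb R^2$. Its Taylor coefficients at $0$ are null, so all its values are null. By (2.1), every $e^{iy\cdot\Pi}U_n$ is null.

Each matrix $f=PfP$ is an integral of $e^{iy\cdot\Pi}$ against a Schwartz function of $y$. Therefore $[fU_n]=fU_n$ is null. ∎

## 7. End of the proof of Proposition 8

We show that the conclusion of Lemma 9 is impossible.

### Cases (A) and (C)

Let $\ell$ range over the finite linear combinations of matrix entries of Fourier coefficients. We first claim that
$$\int Q(z)\,\ell(g)^2\,d\nu\ne0\quad\text{for some $\ell$ and some polynomial }Q.\tag{7.1}$$

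In case (C), the residue of $g_0$ is nonzero, since otherwise $a(\mu)$ would be invertible. Take $Q=1$, and take $\ell$ nonzero on the residue.

In case (A), (4.2) shows that $\ell(g_0)$ extends holomorphically from above across $I$, with continuation $\ell(g_m+g_{-m}-g_0)$. If (7.1) fails, then on $\{\varphi>0\}$
$$\ell(g_0(E+i0))^2+\ell(g_0(E-i0))^2=\ell(g_m)^2+\ell(g_{-m})^2 .$$
Together with (4.2), this gives $\ell(g_0-g_m)\,\ell(g_0-g_{-m})\equiv0$ on the upper half-disc. A vector space is not a union of two proper subspaces. So $g_0=g_m$ or $g_0=g_{-m}$ there, and (3.1) gives $\nabla F_z(0)=\pm m\ne0$.

However, by (2.5), the segment from $a(z)$ to $-iP$ consists of invertible elements. The gradient at $0$ is constant along it, so it equals $0$. This contradiction proves (7.1).

By (7.1), $\int Q\,(g_k)_{ij}(g_l)_{i'j'}\,d\nu\ne0$ for some Fourier indices $k,l$ and some matrix indices. Let $E_{ij}$ be the matrix units in the oscillator basis. Put
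$$f=E_{ji'},\qquad b=Q(z)E_{j'i}U_{-k-l},\qquad q(y)=\int\tau(g^{iy}fgb)\,d\nu.$$
The continuous function $q$ has a nonzero $k$-th Fourier coefficient. By (2.2),
$$\Omega(fU_n,bU_{-n})=q(y(n)).$$

For a matrix $f'$, the quantity $|\Omega(f'U_{n'},bU_{-n})|$ is at most a constant times
$$\int\sum_{p+p'=w}\|g_p\|\|g_{p'}\|\,d|\nu|,\qquad w=n-n'+k+l.$$
The part with $\eta=0$ tends to $0$ as $w\to\infty$. This follows by dominated convergence, because a convolution of two $\ell^2$ sequences vanishes at infinity.

In case (A), the series $g_{\pm m}$ converge absolutely in neighbourhoods of $\pm\eta_m\in\mathbb Rm$. Their contributions therefore decay exponentially in a double cone about $m^\perp$. Also $G\subset\{\pm1\}$ in this case, since $G$ preserves a segment.

Choose $n_1,\dots,n_M$ of rapidly increasing length, with $|q(y(n_i))|\ge\frac12\max|q|$. Take them in a narrow cone about $m^\perp$ in case (A), and in a cone avoiding the mirrors of $G$ in case (C). Then the matrix
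$$\big(\Omega(S(fU_{n_i}),\,bU_{-n_j})\big)_{i,j\le M}$$
is diagonally dominant, and hence invertible. By Lemma 9, its rank is at most $\operatorname{codim}\mathcal T_0$. For large $M$, this is a contradiction.

### Case (B)

The quotient $\mathcal T/\mathcal T_0$ is a finite-dimensional $\mathbb C[z]$-module. So $Q\mathcal T\subset\mathcal T_0$ for some nonzero polynomial $Q$.

Let $f\in\mathcal T$ be $G$-invariant and independent of $z$. Lemmas 6 and 9, Weierstrass approximation and analyticity give, for all $z\in D'$,
$$J:=g_m-g_{m'}=g_{-m'}-g_{-m},$$
$$J_f:=g_mfg_m-g_{m'}fg_{m'}=g_{-m'}fg_{-m'}-g_{-m}fg_{-m}.$$
Clearly $aJ=0$ and $aJ_f=fJ$. Also $J\ne0$, by (3.1).

*Step 1: localization along a line.* Fix $E_0\in\mathcal E$. Choose the basis $n_1,n_2$ so that $m-m'$ is a positive multiple of $n_1$, and the cells of $m,m'$ at $E_0$ meet along $\{s=0,\ t>0\}$.

Fix a small $\kappa>0$, then $\epsilon\ll\kappa$, and then a nonreal $z$ close to $E_0$. By Theorem 3 and (3.5), the following hold.

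- The series $g_m$ and $g_{m'}$ converge absolutely for $t$ near $\kappa$, with $\epsilon\le s\le2\epsilon$ and $\epsilon\le-s\le2\epsilon$ respectively. The analogous statement holds for $g_{-m'},g_{-m}$ near $t=-\kappa$.
- On the two rectangles $|s|\le3\epsilon$, $\kappa/2\le|t|\le\kappa$, the derivative $\partial_tF_z$ is constant. So the noninvertible points there lie on finitely many lines $s=\text{const}$.

The two formulas for each of $J$ and $J_f$ give
$$\|J_p\|+\|(J_f)_p\|\le Ce^{\epsilon|k|-\kappa|l|},\qquad p=kn_1+ln_2.\tag{7.2}$$

*Step 2: a solution with a single growth rate.* We construct a number $\gamma$ with $0<|\gamma|\le2\epsilon$, and a series $\psi=Jx\ne0$, such that for every $\delta>0$
$$\|\psi_p\|\le C_\delta\, e^{\gamma k+\delta|k|-\kappa|l|/2}.\tag{7.3}$$
The series $x$ will decay exponentially, at a rate independent of $\epsilon$.

Use the representation of §3. By (7.2), the matrix $J(\theta)$ is holomorphic for $|\operatorname{Im}\theta|<\kappa$. Let $\chi$ be the indicator of $j\ge0$, and let $\mathcal Y=\{v:e^{-2\epsilon|j|}v\in\ell^2\}$. The entries of $\chi a-a\chi$ decay exponentially in both indices. So
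$$e(\theta)=J(\theta)\big(\chi a(\theta)-a(\theta)\chi\big)$$
is a holomorphic family of compact operators on $\mathcal Y$.

At heights $t$ near $\kappa$, a solution $v\in\mathcal Y$ of $av=0$ satisfies
$$g_{m'}a\chi v=\chi v,\qquad g_ma\chi v=-(1-\chi)v.$$
Hence $ev=v$. In particular $eJ=J$, and this identity extends to the whole strip by analyticity.

Thus $e$ is an idempotent of constant, finite, positive rank, and its range is spanned by the columns of $J$. The shift $v\mapsto v(\cdot+1)$ maps the range at $\theta$ onto the range at $\theta+\alpha$. Holomorphic bundles over an annulus are trivial. So this defines an invertible analytic matrix cocycle, with Lyapunov exponents in $[-2\epsilon,2\epsilon]$.

If $\gamma$ is an exponent at height $t$, Oseledets' theorem gives a subexponentially growing null vector of $a^{(-\gamma,t)}$. This element is then not invertible, because inverses decay exponentially off the diagonal. Consequently, the exponents take finitely many values for $\kappa/2\le|t|<\kappa$. They are nonzero at $t=0$, since $z$ is nonreal.

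The sum of the top $k$ exponents is convex in $t$, for each $k$. It is constant near both ends of $(-\kappa,\kappa)$, so it is constant throughout. Hence all exponents are independent of $t$. Let $\gamma$ be the top one.

We now use [AJS, Theorem 1.2 and §3]. It states that if the $k$-th exponent of an analytic one-frequency cocycle exceeds the next, and the sum of the top $k$ exponents is locally affine in the height, then the cocycle has a dominated splitting whose $k$-dimensional top bundle is holomorphic.

So the Oseledets bundle of $\gamma$ is holomorphic on the strip. On this bundle, Furman's uniform subadditive theorem [Fu], applied to the cocycle and its inverse, bounds the $k$-th iterate by $C_\delta e^{\gamma k+\delta|k|}$ at the heights $\pm\kappa/2$, for all $k\in\mathbb Z$.

Take a nonzero holomorphic section $v(\theta)$ of this bundle. Let $\psi$ and $x$ be the series whose column at site $0$ is $v$ and $(\chi a-a\chi)v$ respectively, padded with zeros to $d\times d$ blocks. Then $\psi=Jx$, and Cauchy's estimates give (7.3).

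*Step 3: a transversal left solution.* Suppose that $G$ contains reflections. It then has at least three, so one of them, $\sigma$, does not preserve $\mathbb Rn_1$. Put $\psi'=\iota_\sigma\psi$.

If $G$ has no reflections, apply Step 2 at $\bar z$ to a nonparallel edge of $\Delta$, and let $\psi'$ be the adjoint of the result. This uses only Lemma 6.

In both cases $\psi'a=0$, and $\psi'$ satisfies (7.3) along a line $\mathbb Rn_1'\ne\mathbb Rn_1$, with a rate $\gamma'$. The two lines are transversal and $\epsilon\ll\kappa$, so the following products converge absolutely in each coefficient:
$$\psi'f\psi=\psi'fJx=\psi'aJ_fx=0\qquad\text{for all $G$-invariant }f.\tag{7.4}$$

Define $\eta_*\ne0$ by $\eta_*\cdot n_1=\gamma$ and $\eta_*\cdot n_1'=\gamma'$. Then $|\eta_*|=O(\epsilon)$, and transversality gives, for every $\delta>0$,
$$\sum_{p+p'=w}\|\psi'_{p'}\|\|\psi_p\|\le C_\delta\, e^{\eta_*\cdot w+\delta|w|}.\tag{7.5}$$

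*Step 4: contradiction.* In (7.4), take $f=S(f_0U_n)$ with $f_0$ a matrix, and multiply on the left by $U_{-n}$. Let $n\to\infty$ in a narrow cone about $-\eta_*$.

If $O\eta_*\ne\eta_*$, then $\eta_*\cdot(n-On)\le-c|n|$. By (7.5), the term belonging to such an $O$ tends to $0$ in each Fourier coefficient.

Suppose that $G$ has no reflections. Then only $O=1$ remains. By (2.2) and density, $(\psi')^{iy}f_0\psi=0$ for all $y$. Taking Fourier coefficients in $y$ gives $\psi'_{p'}f_0\psi_p=0$ for all $p,p',f_0$. This is impossible, since $\psi$ and $\psi'$ are nonzero.

Suppose instead that $\psi'=\iota_\sigma\psi$. Then $\eta_*$ lies on the mirror of $\sigma$. Take $f_0=E_{ii}$ and $n=kn_0$, where $n_0$ is a primitive lattice vector on this mirror. The two remaining terms, $O=1$ and $O=\sigma$, are equal.

The characters $p\mapsto e^{iy(kn_0)\cdot p}$ are dense among the characters of $\Gamma^*/\mathbb Zn_0$. Taking Fourier coefficients therefore separates the lattice lines parallel to the mirror. So the part $\phi U_p$ of $\psi$ on any such line, with $\phi=\sum\phi_kU_{kn_0}$, satisfies
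$$\iota_\sigma(\phi)E_{ii}\phi=0.$$
The entries of $\phi$ are absolutely convergent Fourier series in the single unitary $U_{n_0}$, which $\iota_\sigma$ fixes. Also, $\iota_\sigma(E_{ij})$ is a unimodular multiple of $E_{ji}$. The $(j,j)$ entry of the identity thus gives $\phi_{ij}^2=0$. Hence $\psi=0$, a contradiction.

This proves Proposition 8, and with it Theorem 1. ∎

### Proof of Theorem 2

Take $\mathcal H=\mathbb C$, $H=\sum V_nU_n$ and $a(z)=H-z$, so that $P=K=1$ and $R=0$. Only Lemma 9 needs a new proof.

Here $[W]=W$, so every element of $\mathcal T$ independent of $z$ is null. For $W\in\mathcal X$, we have $2zW=\{H,W\}-\{a,W\}$. The first term again comes from an element of $\mathcal X$, and the second is null by (4.4). Thus $z\mathcal T_0\subset\mathcal T_0$, and Lemma 9 follows. ∎
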